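\documentclass[10pt]{amsart}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\title[The sharp H\"older exponent for finite energy]{The sharp H\"older exponent for Hamiltonian homeomorphisms of finite energy on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rk}[prop]{Remark}

\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\oHam}{\overline{\mathrm{Ham}}}
\newcommand{\Hameo}{\mathrm{Hameo}}
\newcommand{\FHomeo}{\mathrm{FHomeo}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\nz}[1]{\Vert #1\Vert_{C^0}}
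\newcommand{\nh}[1]{\Vert #1\Vert_{\mathrm{Hof}}}

\begin{document}

\begin{abstract}
We determine the H\"older regularity that forces a Hamiltonian homeomorphism of a surface to have finite Hofer energy. On a closed surface or on the disk, every $\alpha$-H\"older Hamiltonian homeomorphism with $\alpha>1/3$ is a hameomorphism in the sense of Oh and M\"uller. On the other hand, some Hamiltonian homeomorphisms which are $1/3$-H\"older, together with their inverses, have infinite energy. Above the threshold we also bound Hofer's norm by the $C^0$-norm and the H\"older constant, and we express the Calabi invariant as an average winding number. The proofs refine Serraille's Lipschitz $C^0$-fragmentation so that the rotation of the fragments is controlled as well.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\subsection{H\"older regularity and Hofer's energy}

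\subsubsection{The threshold on closed surfaces}

Let $(\Sigma,\omega)$ be a closed connected symplectic surface with a Riemannian distance $d$. The group $\Ham(\Sigma)$ of Hamiltonian diffeomorphisms carries the $C^0$-norm and Hofer's norm, and a map that is small for the first can be arbitrarily large for the second. We ask how irregular such a map has to be. Write $[\phi]_\alpha$ for the supremum of $d(\phi(p),\phi(q))/d(p,q)^\alpha$ over $p\neq q$. One consequence of our results is the following inequality.

\begin{coro}\label{coro: Hofer}
There is $\varepsilon>0$ with the following property. For each $\alpha\in(1/3,1]$ there is $C_\alpha>0$ such that every $\phi\in\Ham(\Sigma)$ with $\nz{\phi}\leq\varepsilon$ satisfies
$$\nh{\phi}\leq C_\alpha\left(\nz{\phi}+[\phi]_\alpha^{1/\alpha}\,\nz{\phi}^{3-1/\alpha}\right).$$
\end{coro}

In particular, uniform convergence in $\Ham(\Sigma)$ with bounded $\alpha$-H\"older constants implies convergence for Hofer's distance.

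The question comes from the study of the group $\oHam(\Sigma)$ of Hamiltonian homeomorphisms, the $C^0$-closure of $\Ham(\Sigma)$. Fathi \cite{Fathi} asked whether this group is simple. Oh and M\"uller \cite{OM} introduced the normal subgroup $\Hameo(\Sigma)$ of \emph{hameomorphisms}, which are the time-one maps of continuous Hamiltonian flows, and showed that it contains the time-one maps of $C^{1,1}$ Hamiltonians. Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS} introduced the larger group $\FHomeo$ of \emph{finite energy} homeomorphisms and proved that it is a proper subgroup in the case of the disk. Properness holds on every surface by their work with Mak and Smith \cite{CHMSS1}; see also \cite{PS} for the sphere. Buhovsky \cite{Buh} showed that $\Hameo(S^2)\neq\FHomeo(S^2)$, and observed that membership in these groups is poorly understood even for twist maps.

The known elements of infinite energy are modelled on infinite twists, which are quite irregular. The twist $z\mapsto z\exp(i|z|^{-s})$ has infinite Calabi integral only for $s\geq4$, and it is then at best $1/5$-H\"older. In the other direction, to our knowledge no H\"older exponent $\alpha<1$ was known to imply finite energy. We find the exact threshold.

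\begin{thm}\label{thm: Holder}
If $\alpha>1/3$, then every $\alpha$-H\"older element of $\oHam(\Sigma)$ is a hameomorphism. In particular it has finite energy.
\end{thm}

\begin{thm}\label{thm: sharp}
On every closed symplectic surface, and on the disk, there is a Hamiltonian homeomorphism $\phi$ which does not have finite energy and such that $\phi$ and $\phi^{-1}$ are $1/3$-H\"older.
\end{thm}

Theorem \ref{thm: Holder} makes no assumption on the inverse map. It follows from a criterion which involves only the winding of pairs of points. For a $C^0$-small homeomorphism $f$, let $\tau_f(p,q)$ be the angle through which $f$ turns the vector from $p$ to $q$, counted with full turns. Let $W_f(r)$ be the supremum of $|\tau_f(p,q)|$ over the pairs with $d(p,q)\geq r$. If $f$ is smooth, let $T(f)$ be the largest angle through which its differential turns a reference direction. Precise definitions are given in Section \ref{sec: def}.

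\begin{thm}[Winding criterion]\label{thm: winding}
There are $\varepsilon,C>0$ such that the following holds. Let $\psi\in\oHam(\Sigma)$ satisfy $\delta:=\nz{\psi}\leq\varepsilon$ and
$$E(\psi):=\delta+\int_0^\delta W_\psi(r)\,r\,dr<\infty.$$
Then $\psi$ is a hameomorphism. If $\psi\in\Ham(\Sigma)$, then $\nh{\psi}\leq CE(\psi)$.
\end{thm}

The main step in the proof is the next lemma. It removes all the rotation which takes place below a given scale, while moving points by a distance comparable to that scale.

\begin{lemma}[Area-preserving taming lemma]\label{lem: taming}
There are $\varepsilon,C>0$ such that the following holds for all $0<r\leq\varepsilon$ and $w\geq1$. To each $f\in\Ham(\Sigma)$ with $\nz{f}\leq\varepsilon$ and $W_f(r)\leq w$ one can assign $u_f\in\Ham(\Sigma)$ in such a way that:
\begin{itemize}
\item[(i)] $\nz{u_f}\leq Cr$ and $T(fu_f)\leq Cw$;
\item[(ii)] if $T(f)\leq w$, then $u_f=\Id$;
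\item[(iii)] if $f=f'$ on the ball $B(p,Cr)$, then $u_f(p)=u_{f'}(p)$.
\end{itemize}
\end{lemma}

\begin{rk}
The proof follows the plan of Serraille's area-preserving extension lemma \cite{Ser}, which sharpens those of Entov, Polterovich and Py \cite{EPP} and of Seyfaddini \cite{Sey}. One first works at scale $r$ without regard to the area. One then repairs the area on squares of side comparable to $r$, so that the displacement stays linear in $r$. What we add is the control of the rotation. We also use the sharp fragmentation theorem of \cite{Ser}. Its Lipschitz estimate produces the factor $r^2$ in Proposition \ref{prop: Hofer}, and with the H\"older estimate of \cite{Sey} our argument would not reach the exponent $1/3$.
\end{rk}

\subsubsection{The Calabi invariant on the disk}

On the open unit disk $\D$, the Calabi invariant $\Cal(\phi_H^1)=\int_0^1\int_\D H_t\,\omega\,dt$ is an average winding number, by Fathi \cite{FathiThesis} and Gambaudo and Ghys \cite{GG}. Humili\`ere \cite{Hum} asked to which groups of homeomorphisms it extends. It extends to Lipschitz and to quasiconformal area-preserving maps \cite{FathiThesis,Hai}, and to maps given by suitable generating functions \cite{Hum}. It has a canonical extension to $\Hameo(\D)$ \cite{CHMSS1}, as well as many extensions to $\oHam(\D)$, which depend on the axiom of choice \cite{CHMSS2}. We show that the canonical extension covers all H\"older maps above the threshold, and that the classical formula computes it.

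\begin{thm}\label{thm: disk}
Let $\psi\in\oHam(\D)$ satisfy $\int_0^1W_\psi(r)\,r\,dr<\infty$. Then $\psi\in\Hameo(\D)$ and
\begin{equation}\label{eq: Calabi}
\Cal(\psi)=\frac1{4\pi}\iint_{\D\times\D}\tau_\psi(p,q)\,dp\,dq,
\end{equation}
where the integral converges absolutely.
\end{thm}

\begin{coro}\label{coro: disk}
The conclusions of Theorem \ref{thm: disk} hold for every element of $\oHam(\D)$ that is $\alpha$-H\"older for some $\alpha>1/3$.
\end{coro}

\subsection{Organization of the paper}

Section \ref{sec: def} fixes the notation. In Section \ref{sec: consequences} we estimate the winding of H\"older maps and deduce Theorem \ref{thm: Holder} and both corollaries from Theorems \ref{thm: winding} and \ref{thm: disk}. These two theorems are derived from the taming lemma in Section \ref{sec: criterion}. Section \ref{sec: area} reduces the taming lemma to a version without area constraint, which is proved in Section \ref{sec: smooth}. The annex contains the proof of Theorem \ref{thm: sharp}, which is the only place where Floer theory enters a proof.

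\section{Some definitions and notations}\label{sec: def}

Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH_t$. We put $\Vert H\Vert=\int_0^1(\max H_t-\min H_t)\,dt$, and $\nh{\phi}$ is the infimum of $\Vert H\Vert$ over the Hamiltonians with $\phi_H^1=\phi$. We put $\nz{\phi}=\sup_p d(p,\phi(p))$.

A homeomorphism has \emph{finite energy} if it is the uniform limit of a sequence in $\Ham$ with bounded Hofer norms. It is a \emph{hameomorphism} if it is the time-one map of an isotopy that is the uniform limit of flows $\phi^t_{G_k}$, where $(G_k)$ is a sequence of smooth Hamiltonians that is Cauchy for $\Vert\cdot\Vert$. Hameomorphisms form a group containing $\Ham$ \cite{OM}.

On an open disk in $\C$ we use $\omega=dx\wedge dy$. All Hamiltonians and maps of such a disk are compactly supported, the terms of a sequence are supported in a common compact set, and we extend them trivially to $\C$. A compactly supported area-preserving diffeomorphism of a disk is Hamiltonian. For a hameomorphism $\psi$ of $\D$ and $G_k$ as above, the canonical extension of the Calabi invariant is $\Cal(\psi)=\lim_k\Cal(\phi^1_{G_k})$ \cite[Theorem 1.4]{CHMSS1}.

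The letter $C$ denotes constants which may change from line to line. They depend only on $\Sigma$, its metric and the atlas fixed below, and ``small'' refers to such constants. We write $N_s(A)$ for the closed $s$-neighborhood of $A$.

\medskip

Let $\Omega\subset\C$ be convex with non-empty interior and let $f:\Omega\to\C$ be an orientation-preserving embedding. The space of pairs of distinct points of $\Omega$ has the homotopy type of a circle, along which $(f(q)-f(p))/(q-p)$ has degree zero. This quotient therefore has a continuous argument $\tau_f(p,q)$, unique up to a constant in $2\pi\Z$. If $f$ is smooth, we set
$$\tau_f(p;\xi)=\lim_{t\to0}\tau_f(p,p+t\xi),\qquad\theta_f(p)=\tau_f(p;1).$$
Thus $\theta_f$ is a continuous argument of $\partial_xf$. We will use the following properties.

\begin{itemize}
\item[(W1)] For suitable branches, $\tau_{fg}(p,q)=\tau_f(g(p),g(q))+\tau_g(p,q)$.
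\item[(W2)] We have $|\tau_f(p;\xi)-\theta_f(p)|<\pi$, because a linear map of positive determinant sends half-turns to half-turns. Hence $|\theta_{fg}-\theta_f\circ g-\theta_g|<\pi$.
\item[(W3)] If $f$ is smooth and $p\neq q$, there is $z\in[p,q]$ with $\tau_f(z;q-p)=\tau_f(p,q)$. In particular $\sup|\tau_f|\leq\sup|\theta_f|+\pi$. This is a theorem of Florio \cite[Theorem 1.1]{Flo}. It is stated there for diffeomorphisms of the plane isotopic to the identity, and the germ of $f$ along $[p,q]$ extends to such a diffeomorphism.
\item[(W4)] Suppose that $|f-\Id|\leq\eta$ and that $\Omega$ is the plane or a disk of radius greater than $4\eta$. The set of pairs with $|p-q|\geq4\eta$ is connected, so there is a unique branch satisfying
$$|\tau_f(p,q)|\leq\frac{\pi\eta}{|p-q|}<1\qquad\text{for }|p-q|\geq4\eta.$$
\end{itemize}
We always use the branch of (W4) for compactly supported maps of $\C$ and for $C^0$-small maps. Testing on distant pairs shows that (W1) holds for these branches. For $f\in\oHam(\D)$ we let $W_f(r)=\sup\{|\tau_f(p,q)|:|p-q|\geq r\}$.

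On $\Sigma$ we fix finitely many Darboux charts, defined on neighborhoods of the closures of round open disks $D_1,\ldots,D_n\subset\C$. We require that the concentric disks $D_i'$ of half the radius cover $\Sigma$. A $C^0$-small homeomorphism $f$ has a function $\tau_f$ in each chart. We define $W_f(r)$ as the supremum of $|\tau_f(p,q)|$ over all $i$ and all $p,q\in D_i$ with $d(p,q)\geq r$. For smooth $f$ we define $T(f)$ as the supremum of $|\theta_f|$ over all the $D_i$.

Two charts give values of $\tau_f(p,q)$, and hence of $\theta_f(p)$, that differ by at most $C$. For distant pairs this follows from (W4). For pairs in a ball of fixed small radius, let $\kappa$ be the change of chart. By (W1) the two values differ by $\tau_\kappa(f(p),f(q))-\tau_\kappa(p,q)$, which is bounded, plus a constant. The constant is bounded too, by (W4) applied to a pair whose distance is comparable to that radius. We can thus always compute in a chart where the points lie well inside $D_i$. This gives, for $C^0$-small maps,
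\begin{equation}\label{eq: subadditive}
T(f^{-1}g)\leq T(f)+T(g)+C,\qquad W_{fu}(Cr)\leq W_f(r)+C\quad\text{if }\nz{u}\leq r.
\end{equation}

\section{Proof of some consequences of the winding criterion}\label{sec: consequences}

The H\"older condition on a map controls the winding of its inverse. The preservation of the area is essential here.

\begin{lemma}\label{lem: Holder winding}
Let $\phi\in\oHam(\Sigma)$ be $\alpha$-H\"older, with $0<\alpha\leq1$ and $\delta=\nz{\phi}$ small. For $0<r\leq\delta$,
$$W_{\phi^{-1}}(r)\leq C_\alpha\left(1+\log\frac\delta r\right)\left(1+[\phi]_\alpha^{1/\alpha}\,r^{1-1/\alpha}\right).$$
The same holds for $\phi\in\oHam(\D)$, with $\delta=1$ and a constant depending on $\phi$.
\end{lemma}

\begin{proof}
Put $\psi=\phi^{-1}$. We work in a chart, where $\phi$ has H\"older constant $K\leq C[\phi]_\alpha$, or in the plane in the case of the disk. Let $s=|p-q|\leq C\delta$ and $q'=p+2(q-p)$. We claim that
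\begin{equation}\label{eq: doubling}
|\tau_\psi(p,q')-\tau_\psi(p,q)|\leq2\pi\left(1+s\,(2K/s)^{1/\alpha}\right).
\end{equation}

Let $B$ be the open disk of radius $s$ centered at the midpoint of $\sigma=[q,q']$. Then $p\notin\overline B$, and $\sigma$ is at distance $s/2$ from $\partial B$. Let $a$ be a continuous argument of $\psi(\cdot)-\psi(p)$ on $B$. The left-hand side of \eqref{eq: doubling} equals $|a(q')-a(q)|$.

The set $\psi(B)$ has area $\pi s^2$. Any measurable $J\subset[0,\infty)$ satisfies $\int_Jt\,dt\geq|J|^2/2$. Using polar coordinates at $\psi(p)$, we find a ray $\ell$ from $\psi(p)$ such that $\ell\cap\psi(B)$ has length at most $s$. The components of $\ell\cap\psi(B)$ are intervals with endpoints on $\psi(\partial B)$. If such an interval meets $\psi(\sigma)$, then its image under $\phi$ has diameter at least $s/2$, so its length is at least $(s/2K)^{1/\alpha}$. The number $N$ of components meeting $\psi(\sigma)$ is therefore at most $s(2K/s)^{1/\alpha}$.

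The function $a\circ\phi$ is constant on each component. Hence $a$ takes on $\sigma$ at most $N$ values which are congruent modulo $2\pi$ to the direction of $\ell$. This gives $|a(q')-a(q)|\leq2\pi(N+1)$ and proves the claim.

Now start from a pair with $d(p,q)\geq r$ and double it until (W4) applies. This takes at most $C(1+\log(\delta/r))$ steps, and $s\geq r/C$ at each of them. Since $1-1/\alpha\leq0$, the lemma follows from \eqref{eq: doubling}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Holder} and Corollary \ref{coro: Hofer}]
Let $1/3<\alpha\leq1$ and let $\delta=\nz{\phi}$ be small. As $2-1/\alpha>-1$, Lemma \ref{lem: Holder winding} gives
$$E(\phi^{-1})\leq C_\alpha\left(\delta+[\phi]_\alpha^{1/\alpha}\,\delta^{3-1/\alpha}\right).$$
By Theorem \ref{thm: winding}, $\phi^{-1}$ and $\phi$ are hameomorphisms. For smooth $\phi$ we get Corollary \ref{coro: Hofer}, since $\nh{\phi}=\nh{\phi^{-1}}$. For a general $\alpha$-H\"older $\phi\in\oHam(\Sigma)$, choose $g\in\Ham(\Sigma)$ such that $g\phi$ is $C^0$-small. The map $g\phi$ is still $\alpha$-H\"older, so $g\phi$ and $\phi$ lie in $\Hameo(\Sigma)$.
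\end{proof}

\begin{proof}[Proof of Corollary \ref{coro: disk}]
If $\phi$ is $\alpha$-H\"older with $\alpha>1/3$, then Theorem \ref{thm: disk} applies to $\phi^{-1}$ by Lemma \ref{lem: Holder winding}. The conclusions pass to $\phi$, because $\Cal$ is a homomorphism, $\phi$ preserves the area and $\tau_\phi(p,q)=-\tau_{\phi^{-1}}(\phi(p),\phi(q))$.
\end{proof}

\section{Proof of the winding criterion}\label{sec: criterion}

We first bound the energy of a diffeomorphism of a disk by its winding. Fragmentation carries this bound over to $\Sigma$. We then approximate $\psi$ at every dyadic scale and add up the energies of the increments.

\subsection{An estimate on the disk}

The next lemma combines two known computations. The first identifies the action with an average winding number \cite{FathiThesis,GG,Bec}, and we use the Cauchy--Pompeiu formula for it as in \cite{She}. The second is Alexander's trick, in the forms used in \cite{Hum} and \cite[Lemma 3.2]{Sey}.

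\begin{lemma}\label{lem: Alexander}
Let $D$ be a disk of radius $\rho$ centered at $0$ and let $h\in\Ham(D)$. Then $\Cal(h)=\frac1{4\pi}\iint_{D\times D}\tau_h$. Moreover, $h=\phi_H^1$ for a Hamiltonian $H$ on $D$ such that
$$\sup_t\nz{\phi_H^t}\leq\nz{h},\qquad\Vert H\Vert\leq C\left(\rho\,\nz{h}+\nz{h}^2\sup|\tau_h|\right).$$
\end{lemma}

\begin{proof}
Let $\lambda=\frac12(x\,dy-y\,dx)$. Let $G$ be any Hamiltonian generating $h$, with flow $h^t$ and vector field $X_t=-2i\,\partial_{\bar z}G_t$. The compactly supported function
$$F=\int_0^1\big(G_t+\lambda(X_t)\big)\circ h^t\,dt$$
satisfies $dF=h^*\lambda-\lambda$, and $\int_DF\,\omega=2\,\Cal(h)$ by Stokes' formula. For $z\in D$, the Cauchy--Pompeiu formula gives
$$\int_D\frac{X_t(q)}{q-z}\,dq=2\pi i\,G_t(z),\qquad\int_D\frac{dq}{q-z}=-\pi\bar z.$$
Put $z=h^t(p)$. Since $h^t$ preserves the area,
$$\frac d{dt}\int_D\tau_{h^t}(p,q)\,dq=\mathrm{Im}\int_D\frac{X_t(q)-X_t(z)}{q-z}\,dq=2\pi\big(G_t+\lambda(X_t)\big)(z).$$
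Thus $F(p)=\frac1{2\pi}\int_D\tau_h(p,q)\,dq$, which proves the first statement. We split this integral at $|p-q|=4\nz{h}$ and use (W4) to obtain
$$\max|F|\leq C\left(\rho\,\nz{h}+\nz{h}^2\sup|\tau_h|\right).$$

For $0<s\leq1$ let $h_s(z)=s\,h(z/s)$, so that $\nz{h_s}\leq\nz{h}$. Let $Z$ be the radial vector field, for which $\iota_Z\omega=2\lambda$. The path $s\mapsto h_s$ is generated by $s^{-1}(Z-(h_s)_*Z)$, and so by the Hamiltonian $K_s(z)=2s\,F(h^{-1}(z/s))$. For every $s_0>0$, its Hofer length on $[s_0,1]$ is at most $2\max|F|$. The rescaled isotopy $t\mapsto s_0h^t(\cdot/s_0)$ joins $\Id$ to $h_{s_0}$. It has length $s_0^2\Vert G\Vert$ and moves points by at most $2s_0\rho$. We may assume $h\neq\Id$, and we concatenate the two paths for $s_0$ small enough.
\end{proof}

\subsection{Fragmentation with controlled rotation}

We use \cite[Theorem 1]{Ser} for the covering $(D_i')$. It states that every sufficiently $C^0$-small $h\in\Ham(\Sigma)$ is a product $h_1\cdots h_n$ with $h_i\in\Ham(D_i')$ and $\nz{h_i}\leq C\nz{h}$. The fragments may rotate much more than $h$ does. We correct this by taming the partial products.

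\begin{prop}\label{prop: Hofer}
Let $r>0$ be small and $w\geq1$. If $h\in\Ham(\Sigma)$ satisfies $\nz{h}\leq r$ and $T(h)\leq w$, then $h=\phi_H^1$ with
$$\sup_t\nz{\phi_H^t}\leq Cr,\qquad\Vert H\Vert\leq C(r+r^2w).$$
\end{prop}

\begin{proof}
Write $h=h_1\cdots h_n$ as above and let $f_i=h_1\cdots h_i$, with $f_0=\Id$. Since $\nz{f_i}\leq Cr$, property (W4) gives a constant $C_1$ such that $W_{f_i}(C_1r)\leq1$ for all $i$. Apply Lemma \ref{lem: taming} with the parameters $C_1r$ and $w$, and put $g_i=f_iu_{f_i}$. By (ii) we have $g_0=\Id$ and $g_n=h$. Hence $h=k_1\cdots k_n$, where $k_i=g_{i-1}^{-1}g_i$. By (i) and \eqref{eq: subadditive},
$$\nz{k_i}\leq Cr,\qquad T(k_i)\leq Cw.$$

The maps $f_{i-1}$ and $f_i$ agree outside $D_i'$. By (i) and (iii), $g_{i-1}$ and $g_i$ agree outside a $Cr$-neighborhood of $D_i'$. So $k_i$ is compactly supported in $D_i$, and $k_i\in\Ham(D_i)$. By (W3), $\sup|\tau_{k_i}|\leq Cw$ in this chart. It remains to apply Lemma \ref{lem: Alexander} to each $k_i$ and to compose the $n$ isotopies.
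\end{proof}

\subsection{Proofs of Theorems \ref{thm: winding} and \ref{thm: disk}}

\begin{proof}[Proof of Theorem \ref{thm: winding}]
For $k\geq0$ let $r_k=2^{-k}\delta$ and $w_k=1+W_\psi(r_k)$. As $W_\psi$ is non-increasing, the sequence $(w_k)$ is non-decreasing and
\begin{equation}\label{eq: sum}
\sum_k(r_k+r_k^2w_k)\leq CE(\psi).
\end{equation}
The images under $\psi$ of two points at distance at least $r_k$ stay a definite distance apart. We can therefore choose $f_k\in\Ham(\Sigma)$ so close to $\psi$ that $\nz{\psi^{-1}f_k}\leq r_k$ and $W_{f_k}(r_k)\leq w_k$. Apply Lemma \ref{lem: taming} with the parameters $r_k$ and $w_k$, and put $g_k=f_ku_{f_k}$. Then
$$\nz{\psi^{-1}g_k}\leq Cr_k,\qquad T(g_k)\leq Cw_k.$$

Let $g_{-1}=\Id$ and $h_k=g_{k-1}^{-1}g_k=(\psi^{-1}g_{k-1})^{-1}(\psi^{-1}g_k)$. We have $\nz{h_k}\leq Cr_k$ and $T(h_k)\leq Cw_k$. By Proposition \ref{prop: Hofer}, $h_k=\phi^1_{H_k}$ with $\Vert H_k\Vert\leq C(r_k+r_k^2w_k)$ and $\sup_t\nz{\phi_{H_k}^t}\leq Cr_k$.

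On the time interval $[1-2^{-k},1-2^{-k-1}]$ we run through the path $g_{k-1}\phi^t_{H_k}$, reparametrized so as to be stationary near its ends. This piece has Hofer length $\Vert H_k\Vert$. Let $G_k$ generate the isotopy that stops after the piece of index $k$. By \eqref{eq: sum} the sequence $(G_k)$ is Cauchy. Since $\nz{\psi^{-1}g_{k-1}\phi_{H_k}^t}\leq Cr_k$ and $\psi$ is uniformly continuous, the flows of the $G_k$ converge uniformly to an isotopy ending at $\psi$. Hence $\psi\in\Hameo(\Sigma)$.

We also have $\nh{g_k}\leq CE(\psi)$ for all $k$. If $\psi\in\Ham(\Sigma)$, then Proposition \ref{prop: Hofer} gives
$$\nh{g_k^{-1}\psi}\leq C\big(r_k+r_k^2(w_k+T(\psi))\big),$$
which tends to $0$. This proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: disk}]
Let $r_k=2^{-k}$ and $w_k=1+W_\psi(r_k)$. Choose $f_k$ as above, all supported in a closed disk of radius $\rho<1$ centered at $0$. Instead of Lemma \ref{lem: taming} we apply its planar form, Proposition \ref{prop: planar} below. We take $\Omega=\C$, and for $A$ a closed concentric disk of radius strictly between $\rho$ and $1$.

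For $k$ at least some $k_0$, the resulting maps $g_k=f_ku_k$ are supported in a fixed smaller disk inside $\D$. They satisfy $|\theta_{g_k}|\leq Cw_k$ on $A$ by (a), and $\theta_{g_k}=0$ outside $A$ by (b). Thus $\sup|\tau_{g_k}|\leq Cw_k$ by (W3). Join $\Id$ to $g_{k_0}$ by any Hamiltonian isotopy, and apply Lemma \ref{lem: Alexander} to $g_{k-1}^{-1}g_k$ for $k>k_0$. The previous argument shows that $\psi\in\Hameo(\D)$, and $\Cal(\psi)=\lim\Cal(g_k)$.

Formula \eqref{eq: Calabi} holds for each $g_k$, and $\tau_{g_k}\to\tau_\psi$ pointwise. We may choose $f_k$ with $|\tau_{f_k}-\tau_\psi|\leq1$ on the pairs at distance at least $r_k$. Then
$$|\tau_{g_k}(p,q)|\leq C\big(1+W_\psi(|p-q|/C)\big).$$
For $|p-q|\geq Cr_k$ this follows from (W1) and (W4), and for closer pairs it follows from $\sup|\tau_{g_k}|\leq Cw_k$. The right-hand side is integrable on $\D\times\D$, so we conclude by dominated convergence.
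\end{proof}

\section{Proof of the area-preserving taming lemma}\label{sec: area}

\subsection{Preliminaries}

We need a form of Moser's theorem with bounded rotation. It is obtained from two monotone rearrangements, in the manner of Knothe \cite{Kno}.

\begin{lemma}\label{lem: Moser}
Let $\nu,\nu'$ be area forms on a closed square $Q$ with sides parallel to the axes. Suppose that they agree near $\partial Q$ and have the same integral. Then $(k'k'')^*\nu=\nu'$ for two diffeomorphisms $k',k''$ compactly supported in the interior of $Q$, where $k'$ preserves each horizontal line and $k''$ preserves each vertical line.
\end{lemma}

\begin{proof}
We may take $Q=[0,1]^2$. Let $a,a'$ be the densities of $\nu,\nu'$. Choose a cut-off function $\chi(x,y)=\eta(x)\eta(y)$ with values in $[0,1]$, not identically zero, which vanishes near $\partial Q$ and equals $1$ on the support of $a-a'$. Put
$$m=\int_Q\chi a=\int_Q\chi a',\qquad a''(x,y)=(1-\chi)a+\frac1m\int_0^1(\chi a)(t,y)\,dt\int_0^1(\chi a')(x,t)\,dt.$$
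The function $a''$ is smooth and positive, and equals $a$ near $\partial Q$. It has the same integral as $a$ on each horizontal line, and the same integral as $a'$ on each vertical line. Define $k'(x,y)=(X,y)$ and $k''(x,y)=(x,Y)$ by
$$\int_0^Xa(t,y)\,dt=\int_0^xa''(t,y)\,dt,\qquad\int_0^Ya''(x,t)\,dt=\int_0^ya'(x,t)\,dt.$$
Both maps are the identity near $\partial Q$. The first pulls $a\,\omega$ back to $a''\omega$, and the second pulls $a''\omega$ back to $a'\omega$.
\end{proof}

If a compactly supported diffeomorphism $k$ of $\C$ preserves each horizontal line, or each vertical line, then $(k(q)-k(p))/(q-p)$ is never a negative real number. Hence $|\tau_k|<\pi$.

\subsection{The planar case}

\begin{prop}\label{prop: planar}
There is an absolute constant $C$ such that the following holds. Let $r>0$ and $w\geq1$, let $\Omega\subset\C$ be open and convex, and let $A$ be compact with $N_{Cr}(A)\subset\Omega$. Consider the smooth symplectic embeddings $f:\Omega\to\C$ endowed with a branch such that $|\tau_f(p,q)|\leq w$ for $|p-q|\geq r$. To each of them one can assign an area-preserving diffeomorphism $u$ supported in $N_{Cr}(A)$ in such a way that:
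\begin{itemize}
\item[(a)] $\nz{u}\leq Cr$, and $|\theta_{fu}|\leq Cw$ on $A$;
\item[(b)] if $|\theta_f|\leq w$ on $B(p,Cr)\cap\Omega$, then $u=\Id$ near $p$ and $\theta_{fu}(p)=\theta_f(p)$;
\item[(c)] $u(p)$ depends only on the restriction of $f$ to $B(p,Cr)\cap\Omega$.
\end{itemize}
\end{prop}

The branch of $\tau_{fu}$ is the one given by (W1). By rescaling we may assume that $r=1$. To obtain (c), we adopt the following convention here and in Section \ref{sec: smooth}. Each choice in the construction involves only the data on a set of bounded size. We fix it once and for all as a function of those data, and we choose the identity map whenever there is nothing to correct.

We start from the next lemma, which is proved in Section \ref{sec: smooth}.

\begin{lemma}[Smooth taming lemma]\label{lem: smooth}
There is an absolute constant $c\geq1$ such that the following holds. Let $r=1$, let $w$, $\Omega$ and $f$ be as in Proposition \ref{prop: planar}, and let $A$ be compact with $N_c(A)\subset\Omega$. One can assign to $f$ a diffeomorphism $v$ supported in $N_c(A)$, not necessarily area-preserving, in such a way that:
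\begin{itemize}
\item[(a)] $\nz{v}\leq c$, and $|\theta_{fv}|\leq cw$ on $A$;
\item[(b)] if $|\theta_f|\leq w$ on $B(p,c)\cap\Omega$, then $v=\Id$ near $p$;
\item[(c)] $v(p)$ depends only on the restriction of $f$ to $B(p,c)\cap\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop: planar}]
We first show how to repair the area for any compactly supported diffeomorphism $v$ with $\nz{v}\leq c$. Let $(\chi_j)_{j\in\Z^2}$ be a smooth partition of unity with $\chi_j$ supported in $B(j,1)$. Put
$$\mu=v^*\omega,\qquad\omega_j=\chi_j\omega,\qquad\mu_j=v^*\omega_j.$$
The forms $\omega_j$ and $\mu_j$ are non-negative and have the same integral. Both are supported in the interior of the square $Q_j$ of side $2c+4$ centered at $j$. They are equal if $v=\Id$ on $Q_j$.

Split $\Z^2$ into a bounded number of classes $J_1,\ldots,J_N$, so that the squares of each class are pairwise disjoint. Put $J_{N+m}=J_m$ and define
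$$\nu_0=\mu,\qquad\nu_m=\nu_{m-1}+\frac12\sum_{j\in J_m}(\omega_j-\mu_j)\quad(1\leq m\leq2N).$$
Then $\nu_N=(\mu+\omega)/2$ and $\nu_{2N}=\omega$. All the $\nu_m$ are area forms, because $\nu_m\geq\mu/2$ for $m\leq N$ and $\nu_m\geq\omega/2$ for $m\geq N$.

Applying Lemma \ref{lem: Moser} in the squares $Q_j$ with $j\in J_m$, we get a compactly supported diffeomorphism $k_m$ with $k_m^*\nu_{m-1}=\nu_m$. It is a product of two maps preserving the horizontal and the vertical lines respectively, so $|\tau_{k_m}|<2\pi$. The product $k=k_1\cdots k_{2N}$ satisfies
$$k^*v^*\omega=\omega,\qquad\nz{k}\leq c',\qquad|\tau_k|\leq4\pi N,$$
where $c'$ is an absolute constant. Moreover $k(p)$ depends only on $v$ on a ball of bounded radius around $p$, and $k(p)=p$ if $v$ is the identity on that ball.

Now let $v$ be given by Lemma \ref{lem: smooth} for the compact set $N_{c'}(A)$, and let $u=vk$. For $p\in A$ we have $k(p)\in N_{c'}(A)$, so (a) follows from (W2). Property (c) and the statement on the support follow from the construction. If $C$ is large enough, the assumption in (b) implies that $u$ is the identity on the ball $B(p,5(c+c'))$. On this ball $\tau_u$ is a constant in $2\pi\Z$, which vanishes by (W4). This proves (b).
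\end{proof}

\subsection{Proof of Lemma \ref{lem: taming}}

Let $A_i$ be the closed disk concentric with $D_i$ whose radius is $3/4$ of that of $D_i$. Fix numbers $\rho_1>\cdots>\rho_n>0$ such that $N_{\rho_1}(D_i')\subset A_i$ for all $i$. Let $M$ be a large constant. Starting from $f_0=f$, we define $f_i=f_{i-1}u_i$. Here $u_i\in\Ham(D_i)$ is given by Proposition \ref{prop: planar} applied to $f_{i-1}$ in the $i$-th chart, with $\Omega=D_i$, $A=A_i$ and the parameters $M^ir$ and $M^iw$. By \eqref{eq: subadditive} and induction, the hypotheses of that proposition hold at each step if $M$ is large and $\varepsilon$ is small.

We claim that $|\theta_{f_i}|\leq M^{i+1}w$, in every chart, on $N_{\rho_i}(D_1'\cup\cdots\cup D_i')$. On $N_{\rho_i}(D_i')$ this follows from (a). Let $p\in N_{\rho_i}(D_1'\cup\cdots\cup D_{i-1}')$. As $r$ is small, the induction hypothesis gives $|\theta_{f_{i-1}}|\leq M^iw$ on the ball of radius $CM^ir$ around $p$. If $p\in D_i$, then (b) gives $\theta_{f_i}(p)=\theta_{f_{i-1}}(p)$. Otherwise $u_i$ is the identity on a ball of fixed radius around $p$, and the same equality holds. This proves the claim.

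Put $u_f=u_1\cdots u_n$. The claim for $i=n$ gives (i). If $T(f)\leq w$, then (b) shows successively that $u_1,\ldots,u_n$ are all the identity, which is (ii). Finally (iii) follows from $n$ applications of (c). \qed

\section{Proof of the smooth taming lemma}\label{sec: smooth}

We look for a graph, close to a standard one, whose edges are mapped by $f$ to curves that turn little. We then remove the rotation inside each face. The \emph{turning} of a smooth embedded curve is the supremum, over its subarcs, of the oscillation of a continuous argument of the tangent vector.

\subsection{Two lemmas}

For a horizontal or vertical segment $\sigma$, put $R_\sigma=\sigma+[-1,1]^2$ and $R_\sigma^+=\sigma+(-2,2)^2$. The first lemma provides the edges.

\begin{lemma}\label{lem: arc}
Let $f:R_\sigma^+\to\C$ be a smooth orientation-preserving embedding with $|\tau_f(p,q)|\leq w$ for $|p-q|\geq1$. Then the endpoints $a,b$ of $\sigma$ are joined in $R_\sigma^+$ by a smooth embedded arc whose image under $f$ has turning at most $2w+40$.
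\end{lemma}

\begin{proof}
Write $R=R_\sigma$. Approximate $f|_R$ by a piecewise linear embedding $g$ which agrees with $f$ at $a$ and $b$. We may assume that $g(R)\subset f(R_\sigma^+)$ and that $|\tau_g(p,q)|\leq w+1$ for $|p-q|\geq1$.

Let $\gamma$ be the shortest path from $g(a)$ to $g(b)$ in the polygon $\Pi=g(R)$. It is a simple polygonal path with vertices $P_j=\gamma(t_j)$, $0\leq j\leq m$, and it changes direction at each inner vertex. Such a vertex lies on $\partial\Pi$. Moreover, the angle smaller than $\pi$ between its two edges contains a short segment leaving $\Pi$ from that vertex, since otherwise $\gamma$ could be shortened.

Let $\vartheta_j$ be an argument of the edge $e_j=[P_{j-1},P_j]$, with $|\vartheta_{j+1}-\vartheta_j|<\pi$. It suffices to bound the oscillation of $(\vartheta_j)$ by $2w+40$, for we can then round the corners inside $f(R_\sigma^+)$ and pull back by $f$. We may assume $m\geq3$. The maximum and the minimum of $(\vartheta_j)$ are attained at \emph{extremal} edges. By this we mean $e_1$, $e_m$, and the edges at whose two ends $\gamma$ turns in opposite directions.

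\medskip

\noindent\textbf{Step 1.} Put $\beta=g^{-1}\circ\gamma$. For each extremal edge $e_j$ we find parameters $t_{j-1}\leq s<t\leq t_j$ with $|\beta(s)-\beta(t)|\geq1$. For $e_1$ and $e_m$ we take the two ends, since one of them is on $\sigma$ and the other on $\partial R$.

Let $e_j$ be another extremal edge. Extend it at both ends by the short segments above, and join these outside $\Pi$. We obtain a Jordan curve $J$ with $J\cap\Pi=e_j$. As the two turns are opposite, the parts of $\gamma$ before and after $e_j$ lie on opposite sides of $J$. So $J$ separates $g(a)$ from $g(b)$, and $g(\sigma)$ meets $e_j$. We take $s=t_{j-1}$, for which $\beta(s)\in\partial R$, and we take $t$ with $\beta(t)\in\sigma$.

\medskip

\noindent\textbf{Step 2.} Let $S(s,t)$ be a continuous argument of $\beta(t)-\beta(s)$ for $s<t$. Then
$$S(s,t)+\tau_g(\beta(s),\beta(t))$$
is a continuous argument of $\gamma(t)-\gamma(s)$. For a suitable branch of $S$, it equals $\vartheta_j$ whenever $t_{j-1}\leq s<t\leq t_j$, for all $j$. Put $S_0=S(t_1,t_{m-1})$. We show that $|S(s,t)-S_0|\leq5\pi$ for the pairs of Step 1.

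Since $R$ is convex, $S(s,\cdot)$ has oscillation at most $\pi$ when $\beta(s)\in\partial R$. The same holds for $S(\cdot,t)$ when $\beta(t)\in\partial R$. For $2\leq j\leq m-1$, we compare $S(t_{j-1},t)$ first with $S(t_{j-1},t_{m-1})$ and then with $S_0$, and get $|S(t_{j-1},t)-S_0|\leq2\pi$.

For $e_1$, note that $\beta|_{[t_1,t_{m-1}]}$ is a simple arc with ends on $\partial R$. It can be closed to a Jordan curve by an arc outside $R$ along which the argument seen from $a$ varies by less than $2\pi$. Hence $|S(t_0,t_1)-S(t_0,t_{m-1})|\leq4\pi$, while $|S(t_0,t_{m-1})-S_0|\leq\pi$. The edge $e_m$ is treated symmetrically.

We conclude that $|\vartheta_j-S_0|\leq w+1+5\pi$ for each extremal edge, which proves the lemma.
\end{proof}

The second lemma deals with the faces. It adapts Smale's proof that the group of diffeomorphisms of the square is contractible \cite{Sma}. A \emph{box} is a set
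$$\{(x,y):y_0\leq y\leq y_1,\ l_0(y)\leq x\leq l_1(y)\},$$
where $y_0<y_1$ and $l_0<l_1$ are smooth functions.

\begin{lemma}\label{lem: box}
Let $G$ be a smooth orientation-preserving embedding defined near a box $B$. Suppose that $\theta_G$ takes its values in a compact interval $I$ near $\partial B$. Then there is a diffeomorphism $v$, compactly supported in the interior of $B$, such that $\theta_{Gv}(B)\subset N_6(I)$.
\end{lemma}

\begin{proof}
The box is the image of $[0,1]^2$ under a diffeomorphism that preserves the positive horizontal direction. We may therefore assume that $B=[0,1]^2$. Let $\chi:\mathbb R\to N_1(I)$ be smooth and equal to the identity on $I$. The vector field
$$Y=(DG)^{-1}\left(e^{i(\chi(\theta_G)-\theta_G)}\,\partial_xG\right)$$
has no zero and equals $\partial_x$ near $\partial B$. By the Poincar\'e--Bendixson theorem, each of its trajectories runs from the left side to the right side of $B$. Say that the trajectory starting at $(0,y)$ ends at $(1,b(y))$. Then $b$ is a diffeomorphism of $[0,1]$, equal to the identity near $0$ and $1$.

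Reparametrizing the trajectories, we get a diffeomorphism $v'$ of $B$ such that $\partial_xv'$ is a positive multiple of $Y\circ v'$. We can arrange that $v'$ is the identity near the left, bottom and top sides, and that $v'(x,y)=(x,b(y))$ near the right side. The branch of $\theta_{Gv'}$ that agrees with $\theta_G$ near the left side is $\chi\circ\theta_G\circ v'$.

Let $\eta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Put
$$v''(x,y)=\big(x,(1-\eta(x))y+\eta(x)b^{-1}(y)\big).$$
Then $|\theta_{v''}|<\pi/2$, and $v=v'v''$ is the identity near $\partial B$. By (W2), the values of $\theta_{Gv}$ lie within $1+\pi+\pi/2<6$ of $I$.
\end{proof}

\subsection{The standard wall}

Let $\Lambda\subset\C$ be the lattice generated by $20+10i$ and $-20+10i$. To each $z\in\Lambda$ we associate one horizontal segment and two vertical ones:
$$\sigma_z=z+[-17,17],\qquad\sigma_z^\pm=z\pm14+i[-3,13].$$
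The rectangles $R^+_\sigma$ of the horizontal segments are pairwise disjoint, and so are those of the vertical segments. The rectangle of $\sigma_z^\pm$ meets exactly two horizontal rectangles, namely those of $z$ and of $z\pm20+10i$. If we join the endpoints of each segment by an arc inside its rectangle, then the vertical arc necessarily meets these two horizontal arcs. This way of assembling a graph from crossings of overlapping rectangles is familiar from planar percolation.

Fix a smooth closed convex disk $\Delta_0\subset R_{\sigma_0}$ whose boundary contains the two segments $\sigma_0\pm i/2$. We call the translates $\Delta_z=z+\Delta_0$ the \emph{bodies}. The part of $\sigma_z^\pm$ between its two bodies is a \emph{leg}. The \emph{standard wall} $\Gamma$ is the union of the legs and of the boundaries of the bodies. It is a trivalent graph, and collapsing each body to a point turns it into the square lattice.

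The faces of $\Gamma$ are the interiors of the bodies and the translates under $\Lambda$ of the face containing the point $20$. Each face meets every horizontal line in an interval or not at all. It follows that any compact subset of a face lies in the interior of a box contained in that face. Indeed, the functions $l_0,l_1$ can be chosen constant near any given height, and these local choices can be glued by a partition of unity in $y$.

\subsection{Proof of Lemma \ref{lem: smooth}}

Let $L$ be an absolute constant, to be fixed in Step 4. A face is \emph{active} if it meets $N_L(A)$. A segment $\sigma$ is \emph{active} if $R_\sigma^+$ meets the closure of an active face. In this proof all constants are absolute, and those of Steps 1 to 3 do not depend on $L$.

\medskip

\noindent\textbf{Step 1. A new wall.} If a segment $\sigma$ is not active, or if $\theta_f$ has oscillation at most $2w$ on $R_\sigma^+$, we keep the corresponding body or vertical segment unchanged. In the second case its boundary, or the segment itself, has an image of turning at most $Cw$, by (W2).

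In all other cases we use the arc given by Lemma \ref{lem: arc}. If $\sigma$ is vertical, we replace it by this arc. If $\sigma=\sigma_z$, we take a thin smooth neighborhood of the image of the arc, bounded by two parallel curves and two caps. We replace $\Delta_z$ by the preimage of this neighborhood, which lies in $R_\sigma^+$. In both cases the new curve has an image of turning at most $Cw$.

We choose the new bodies first, with boundaries transverse to the standard vertical segments. We then choose the new vertical arcs transverse to the boundaries of the bodies. Both conditions can be achieved by $C^1$-small perturbations.

Denote the resulting bodies by $\Delta_z'$. Each of them contains an arc joining the endpoints of $\sigma_z$, so each vertical arc meets its two bodies, and it meets no other body. In each vertical arc we select a subarc that joins the two bodies and whose interior avoids both. These new legs and the curves $\partial\Delta_z'$ form a graph $\Gamma'$.

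\medskip

\noindent\textbf{Step 2. Moving $\Gamma$ to $\Gamma'$.} Collapse each $\Delta_z'$ to a point. Then $\Gamma'$ becomes a proper embedding of the square lattice in the plane, which is standard outside a compact set. Consider an elementary $4$-cycle of the lattice. Removing its vertices leaves a connected unbounded graph, and every edge not in the cycle has an endpoint in that graph. So the rest of the lattice lies outside the cycle, and the cycle bounds a face.

The cyclic order of the four legs at each body is therefore the standard one or its reverse. Adjacent bodies share a face, so the same alternative holds at all of them. It is the standard one, since this is the case far away.

Hence there is an orientation-preserving diffeomorphism $v_0$ of $\C$ which maps each vertex, edge and face of $\Gamma$ to the corresponding one of $\Gamma'$. We construct it first near the vertices, where both graphs consist of an arc ending transversally on a smooth curve. We then extend it along the edges, and finally over the faces by the smooth Schoenflies theorem. By our convention it is the identity wherever the nearby pieces are standard.

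Corresponding edges lie in the same rectangle $R^+_\sigma$, and a face lies in the convex hull of its boundary. Thus $\nz{v_0}\leq C$.

\medskip

\noindent\textbf{Step 3. The faces.} Put $G=fv_0$ and let $\Phi$ be an active face. Along an edge of $\partial\Phi$ with tangent vector $\xi$, the function $\tau_G(p;\xi)+\arg\xi$ is an argument of the tangent vector of the image curve. By Step 1 and (W2), $\theta_G$ has oscillation at most $Cw$ on each of these edges, and hence on $\partial\Phi$.

If $\theta_G$ has oscillation at most $2w$ on $\Phi$, we do nothing. Otherwise let $I=N_1(\theta_G(\partial\Phi))$. The points of $\Phi$ at which $\theta_G$ is not in the interior of $I$ form a compact set. We enclose it in the interior of a box contained in $\Phi$ and apply Lemma \ref{lem: box}.

Let $v_1$ be the product of the diffeomorphisms obtained in this way, and put $v=v_0v_1$. The complement of the boxes is connected, so $\theta_{v_1}=0$ there. Consequently $\theta_{fv}$ has oscillation at most $Cw$ on the closure of each active face. Moreover $\nz{v}\leq c_0$ for an absolute constant $c_0\geq1$ that does not depend on $L$.

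\medskip

\noindent\textbf{Step 4. Conclusion.} Take $L=5c_0$. Let $p\in A$ and $q=p+4c_0$. Then $|v(p)-v(q)|\geq1$, so the hypothesis on $f$ together with (W1) and (W4) gives $|\tau_{fv}(p,q)|\leq w+1$. The segment $[p,q]$ is horizontal, so by (W3) it contains a point at which $|\theta_{fv}|\leq w+1$. It is covered by the closures of a bounded number of faces, all of them active. Step 3 now gives $|\theta_{fv}(p)|\leq Cw$, which proves (a).

All the modifications take place within a bounded distance of $A$. Each of them depends only on $f$ on a set of bounded size, and not on the branch of $\tau_f$. This gives (c) and the statement on the support. Finally, suppose that $|\theta_f|\leq w$ on a large enough ball around $p$. Then all the bodies and legs near $p$ are kept in Step 1, the map $v_0$ is the identity on the faces near $p$, and Step 3 leaves these faces untouched. This proves (b). \qed

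\section{Annex: Discussion on the exponent in Theorem \ref{thm: Holder}}

We prove Theorem \ref{thm: sharp} by composing twists at infinitely many scales, each scale contributing a fixed amount to the Calabi invariant. A plain composition would multiply the H\"older constants. To avoid this, we make each twist rigid on most of its support.

\begin{lemma}\label{lem: block}
There are $a,K>0$ such that the following holds. For every disk $B\subset\C$ of radius $\rho\leq1$ and every $\eta\in(0,1)$, there is an autonomous Hamiltonian $H\geq0$, compactly supported in $B$, whose time-one map $t$ satisfies:
\begin{itemize}
\item $\int_BH\,\omega\geq a\cdot\area(B)$;
\item $t$ and $t^{-1}$ are $1/3$-H\"older on $\overline B$ with constant $K$;
\item $t$ is locally a rotation on an open subset of $B$ of area at least $(1-\eta)\,\area(B)$.
\end{itemize}
\end{lemma}

\begin{proof}
We center $B$ at $0$. For a smooth function $\beta\geq0$ compactly supported in $(0,\rho)$, the twist $z\mapsto ze^{i\beta(|z|)}$ is the time-one map of $H(z)=\int_{|z|}^\rho\beta(s)s\,ds$. We have $\int_BH\,\omega=\pi\int_0^\rho\beta(s)s^3\,ds$.

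Fix a non-zero smooth function $b\geq0$ compactly supported in $(0,1)$. The twist $t_\infty$ given by $\beta(s)=\rho^{-2}b(s/\rho)$ has $\int_BH\,\omega=2a\cdot\area(B)$, where $a=\frac12\int_0^1b(s)s^3\,ds$. For $p,q\in\overline B$,
$$|t_\infty^{\pm1}(p)-t_\infty^{\pm1}(q)|\leq\min\big(C\rho^{-2}|p-q|,\,2\rho\big)\leq K_0|p-q|^{1/3},$$
where $K_0$ depends only on $b$.

Let $S$ be a smooth non-decreasing function with $S(0)=0$ and $S(x+1)=S(x)+1$, which is locally constant outside $N_{\eta/8}(\frac12+\Z)$. Let $t_m$ be the twist given by $\beta(s)=\rho^{-2}b(S(ms/\rho)/m)$. Then $t_m^{\pm1}\to t_\infty^{\pm1}$ uniformly, and the maps $t_m^{\pm1}$ have a Lipschitz constant $M$ independent of $m$.

For $|p-q|\leq M^{-3/2}$ we get $|t_m^{\pm1}(p)-t_m^{\pm1}(q)|\leq|p-q|^{1/3}$. For the remaining pairs, uniform convergence gives the constant $K_0+1$ when $m$ is large. The other two conditions also hold for large $m$.
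\end{proof}

To detect infinite energy we use the link spectral invariants of \cite[Theorems 1.1 and 1.13, and Section 3]{CHMSS1}. To a monotone Lagrangian link $\underline L$ in $\Sigma$, which is a finite union of disjoint circles satisfying an area condition, they associate a function $c_{\underline L}$ of the Hamiltonian with the following properties.
\begin{itemize}
\item It is non-decreasing, satisfies $\int_0^1\min H_t\,dt\leq c_{\underline L}(H)\leq\int_0^1\max H_t\,dt$, and vanishes if $H$ is supported away from $\underline L$.
\item The difference $c_{\underline L}(H)-c_{\underline L'}(H)$ depends only on $\phi_H^1$, and it extends $C^0$-continuously to $\oHam(\Sigma)$.
\item There is a sequence of monotone links $\underline L^m$ such that $c_{\underline L^m}(H)\to\area(\Sigma)^{-1}\int_0^1\int_\Sigma H_t\,\omega\,dt$ for every $H$.
\end{itemize}
The last paragraph of the proof below is the argument applied to infinite twists in \cite{CHS,CHMSS1}.

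\begin{proof}[Proof of Theorem \ref{thm: sharp}]
The case of the disk follows by embedding it in a sphere and carrying out the construction inside it, so we work on $\Sigma$. Fix a monotone link $\underline L'$. Let $O_0$ be a round open disk of diameter at most $1$ in a Darboux chart, with closure disjoint from $\underline L'$. We use the Euclidean distance of this chart.

We construct $\phi_k\in\Ham(O_0)$ and open sets $O_k\subset O_0$ such that $\phi_k$ is locally an isometry on $O_k$, starting from $\phi_0=\Id$. Given $\phi_{k-1}$ and $O_{k-1}$, choose $d_k\in(0,1]$ so small that the open set
$$O'=\{p:\overline B(p,d_k)\subset O_{k-1}\}$$
fills most of $O_{k-1}$. Fill most of $O'$ with finitely many disjoint disks of radius at most $2^{-k-1}d_k$. Let $H_k$ be the sum of the Hamiltonians of Lemma \ref{lem: block} in these disks, let $t_k$ be its time-one map, and put $\phi_k=\phi_{k-1}t_k$. Let $O_k$ be the union of the open sets provided by that lemma. We can arrange that $\area(O_k)\geq(1-2^{-k-1})\area(O_{k-1})$. Then
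\begin{equation}\label{eq: mass}
\int H_k\,\omega\geq a\cdot\area(O_k)\geq\frac a2\,\area(O_0)\qquad\text{for all }k\geq1.
\end{equation}

The map $t_k$ is $1/3$-H\"older on $O_0$ with constant $2K+1$. To see this for two points that do not lie in a common disk, cut the segment between them where it leaves the disks containing its endpoints. The map $\phi_{k-1}$ is an isometry on $B(p,d_k)$ for each $p\in O'$. In particular $|\phi_k-\phi_{k-1}|\leq2^{-k}d_k$.

Let $K_k$ be the $1/3$-H\"older constant of $\phi_k$ on $O_0$, and let $p,q\in O_0$. If $|p-q|\geq d_k/2$, then
$$|\phi_k(p)-\phi_k(q)|\leq K_{k-1}|p-q|^{1/3}+2^{1-k}d_k\leq(K_{k-1}+2^{2-k})|p-q|^{1/3}.$$
Suppose now that $|p-q|<d_k/2$. If neither point lies in one of the disks, then $\phi_k$ agrees with $\phi_{k-1}$ at both. If $p$ lies in one of them, then $t_k(p)$ and $t_k(q)$ belong to $B(p,d_k)$, so $|\phi_k(p)-\phi_k(q)|=|t_k(p)-t_k(q)|$. Altogether
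$$K_k\leq\max\big(K_{k-1}+2^{2-k},\,2K+1\big),$$
and $(K_k)$ is bounded. The same argument applies to $\phi_k^{-1}=\phi_{k-1}^{-1}\circ(\phi_{k-1}t_k^{-1}\phi_{k-1}^{-1})$, with the images of the disks under $\phi_{k-1}$. So $\phi_k$ and $\phi_k^{-1}$ converge uniformly, and the limit $\phi\in\oHam(\Sigma)$ is $1/3$-H\"older together with its inverse.

Let $G_k$ be the Hamiltonian, supported in $O_0$, that generates $s\mapsto\phi^s_{H_1}\cdots\phi^s_{H_k}$. As the $H_j$ are non-negative, the sequence $(G_k)$ is non-decreasing. Its integrals tend to infinity by \eqref{eq: mass}. Put $\zeta_m=c_{\underline L^m}-c_{\underline L'}$. By continuity and monotonicity, for every $k$,
$$\zeta_m(\phi)=\lim_{l\to\infty}c_{\underline L^m}(G_l)\geq c_{\underline L^m}(G_k).$$
Letting $m$ and then $k$ tend to infinity, we see that $\zeta_m(\phi)\to\infty$. On the other hand $|\zeta_m|\leq\nh{\cdot}$ on $\Ham(\Sigma)$. By continuity, the sequence $(\zeta_m)$ is bounded at every homeomorphism of finite energy. Hence $\phi$ does not have finite energy.
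\end{proof}

\begin{rk}
The maps $t_k$ tend uniformly to the identity with bounded $1/3$-H\"older constants. Their Hofer norms stay bounded away from zero, since $\nh{t_k}\geq\lim_m\zeta_m(t_k)$ and \eqref{eq: mass} holds. So the convergence statement that follows Corollary \ref{coro: Hofer} also fails for $\alpha=1/3$.
\end{rk}

\end{document}
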